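\documentclass[a4paper,11pt]{amsart}

\usepackage{amssymb}

\newtheorem*{prop*}{Proposition}
\newtheorem*{thm*}{Theorem}
\newtheorem*{lem*}{Lemma}
\newtheorem*{cor*}{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Disc}{\operatorname{Disc}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\om}{\omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\De}{\Delta}
\renewcommand{\phi}{\varphi}

\begin{document}
\title[An exotic compact quotient]{An exotic compact quotient\\
  of $SU(4,2)/Sp(2,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We construct a Zariski dense discrete subgroup of $SU(4,2)$ which
  acts properly and cocompactly on the symmetric space
  $SU(4,2)/Sp(2,1)$. The quotient is neither standard nor a
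  deformation of a standard quotient. The group is the monodromy of a
  variation of Hodge structure attached to a family of plane quartics.
  It is also the fundamental group of a projective fourfold of
  negative sectional curvature which is not homotopy equivalent to a
  locally symmetric space.
\end{abstract}

\maketitle

\section{Introduction}\label{1}
A compact quotient of a reductive homogeneous space $G/H$ is given by
a discrete subgroup $\Ga\subset G$ which acts properly and cocompactly
on $G/H$. For non--compact $H$ the basic construction is due to
Kobayashi \cite{Kobayashi}. One finds a reductive subgroup of $G$
which acts properly and cocompactly, and takes a cocompact lattice in
it. Such quotients are called \textit{standard}, and the irreducible
symmetric spaces which admit them are listed in \cite{KY}. For each
space on this list one asks whether there are any other compact
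quotients. See \cite{KT,KMT} for recent accounts of the subject.

The known non--standard quotients are of two kinds. Some are small
deformations of standard ones, see \cite{Kassel,KK} and references
therein. Others are \textit{exotic}, meaning that they are not
deformations of standard quotients. These have been found for some
group manifolds, starting with Salein's work \cite{Salein}, and for
$SO(2n,2)/U(n,1)$ through the work of Lee--Marquis \cite{LM} and
Monclair--Schlenker--Tholozan \cite{MST}. All these spaces also have
standard quotients with non--standard deformations. The spaces
$SU(2n,2)/Sp(n,1)$ are more rigid. Their standard quotients come from
$U(2n,1)$, and by the classification of Kannaka and Kobayashi
\cite{KK} small deformations of these remain standard. For $n=1$ the
space is locally anti--de~Sitter space of dimension five, which is
covered by Zeghib's conjecture \cite{Zeghib} that all compact
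quotients are standard. For $n\geq 2$ it has been open whether a
non--standard compact quotient exists.

Here we settle the case $n=2$ by constructing an exotic compact
quotient of $SU(4,2)/Sp(2,1)$. The group $\Ga$ is Zariski dense, and
no subgroup of finite index in $\Ga$ is even abstractly isomorphic to
a cocompact lattice in a reductive group, see Theorem \ref{3.3} and
its corollary. The geometric object behind $\Ga$ is a projective
fourfold $M$ whose universal cover is a spacelike complex hypersurface
in the space of negative lines of $\C^{4,2}$. The induced K\"ahler
metric has negative sectional curvature. Compact K\"ahler manifolds of
negative curvature other than ball quotients were constructed in
\cite{Mostow-Siu,Deraux,Stover-Toledo}. Our example has the additional
feature that its fundamental group embeds into a cocompact arithmetic
lattice in $SU(4,2)$.

We obtain $M$ in Section \ref{2} from the periods of
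$x^{7/12}y^{5/6}f^{-1/2}\,\frac{dx\wedge dy}{xy}$, where $f$ runs
through an explicit family of quartic polynomials. The strategy is
that of Deligne and Mostow \cite{DM}, who pass to a cover on which the
local monodromy is trivial and show that the period map is unramified
there. This has been extended to other ball quotients, for example in
\cite{CHL}, and cyclic covers in higher dimensions are studied in
\cite{YZ}. Our Hodge numbers are $(1,4,1)$, as for the family of K3
surfaces in \cite{MSY}, whose periods fill out a piece of a quadric.
In our case there is no invariant bilinear form, and the periods sweep
out a hypersurface which is neither a quadric nor a hyperplane.

Section \ref{3} contains a general criterion for such a hypersurface
to give a compact quotient of $SU(2n,2)/Sp(n,1)$. Its main hypothesis
is ampleness of one line bundle, which in the example amounts to a
certain point lying in a certain triangle.

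Standard facts on toric surfaces and on polarised variations of Hodge
structure are used freely. The other results we need are stated where
they are applied.

\section{A fourfold uniformised by a spacelike hypersurface}\label{2}

\subsection{A toric family of plane quartics}\label{2.1}
Let $\A=\C^7$ be the space of coefficients of the polynomials
$$
f=(a_0+a_1x)^3+c_{11}xy+c_{21}x^2y+c_{12}xy^2+c_{22}x^2y^2+c_{13}xy^3 .
$$
We denote points of $\A$ by $f$. The Newton polygon $\De_f$ is the
convex hull of a subset of the seven points $(0,0)$, $(3,0)$, $(1,1)$,
$(2,1)$, $(1,2)$, $(2,2)$, $(1,3)$. For general $f$ it is the
quadrilateral
$$
\De=\{(i,j): j\geq 0,\ j\leq 3i,\ i+j\leq 4,\ 2i+j\leq 6\}.
$$
The torus $\T=(\C^*)^3$ acts on $\A$ by $f\mapsto\lambda^3f(\mu x,\nu
y)$, with $a_0\mapsto\lambda a_0$. We record weights with respect to
$(\lambda^3,\mu,\nu)$, so $a_0$, $a_1$ and $c_{ij}$ have weights
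$(\frac13,0,0)$, $(\frac13,1,0)$ and $(1,i,j)$. Any six of these
generate the character lattice. Hence the action is free outside a
subset of codimension two. Put
$$
p=(\tfrac76,\tfrac53),\qquad p^*=(\tfrac56,\tfrac73),\qquad
\alpha=\tfrac12(1,p),\qquad \delta=\tfrac1{12}(1,1,2).
$$

Let $\A^s$ be the set of those $f$ for which $p$ is an interior point
of $\De_f$. Its complement has codimension two, and on $\A^s$ we have
\begin{equation}\label{stable}
(a_0,c_{11})\neq 0,\qquad (c_{12},c_{13})\neq 0,\qquad
(a_1,c_{21},c_{22})\neq 0.
\end{equation}
The point $p$ lies in the open triangle $\{i>1,\ j>i,\ i+j<3\}$, which
meets no segment joining two of the seven points. So for every
rational point $q$ in this triangle, $\A^s$ is both the stable and the
semistable locus for the weight $(1,q)$. Thus $X:=\A^s/\T$ is a
projective toric fourfold, and $(1,q)$ defines an ample class on $X$.
Since $\alpha-\delta=\frac5{12}(1,\frac65,\frac85)$, we see that
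\begin{equation}\label{ample}
\alpha\text{ and }\alpha-\delta\text{ are ample on }X.
\end{equation}

We also need the polynomial
$f^\sharp(x,y):=a_0^{-3}f(a_0^3c_{13}^2x,\,y/c_{13})$. This is the
member of our family in which $a_0$ and $c_{13}$ are replaced by $1$,
and $c_{12},c_{11},a_1,c_{22},c_{21}$ by
$$
c_{12},\qquad c_{13}c_{11},\qquad a_0^2c_{13}^2a_1,\qquad
a_0^3c_{13}^2c_{22},\qquad a_0^3c_{13}^3c_{21}.
$$
In particular, $f^\sharp$ is defined for all $f\in\A$. By
\eqref{stable} these five expressions have no common zero on $\A^s$.
Now $p^*$ is interior to each triangle spanned by $(0,0)$, $(1,3)$ and
one of the other five points. Hence $p^*$ is interior to
$\De_{f^\sharp}$ for all $f\in\A^s$. Moreover, the five expressions
have weights $12k\delta$ for $k=1,\dots,5$. They define a surjective
morphism $X\to\PP(1,2,3,4,5)$, so
\begin{equation}\label{big}
\delta^4>0.
\end{equation}

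Finally, put $r=a_1c_{11}-a_0c_{21}$. If $a_0a_1\neq0$, then the curve
$f=0$ meets the line $y=0$ only at $x_0=-a_0/a_1$, with multiplicity
three. It is smooth there if and only if $r\neq 0$.

\begin{lem*}
  There is a nonzero polynomial $D$ on $\A$ of weight $(14,20,21)$
  with the following property. If $a_0a_1c_{13}c_{22}r\neq0$, then
  $D(f)=0$ if and only if the curve $f=0$ has a singular point in
  $(\C^*)^2$. For $f$ outside a subset of codimension two, all
  singular points in $(\C^*)^2$ are nodes.
\end{lem*}
\begin{proof}
  Let $\Disc$ be the discriminant on the nine--dimensional space of
  all polynomials supported in $\De$, that is, the equation of the
  dual variety of the toric surface of $\De$. We use \cite[Chapter 10,
  Theorems 1.2 and 1.4]{GKZ}. The weight of the principal determinant
  is $\sum\operatorname{area}(\tau)\sum_{v}(1,v)$, where $\tau$ runs
  through a triangulation, $v$ through the vertices of $\tau$, and a
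  unimodular triangle has area one. This gives
  $6(3,5,2)+4(3,3,5)=(30,42,32)$. The principal determinant is the
  product of $\Disc$, the discriminant of the cubic on the bottom
  edge, and powers of the vertex coefficients. The exponent of a
  vertex is the area lost by the convex hull when that lattice point
  is removed. For $(0,0)$, $(3,0)$, $(2,2)$, $(1,3)$ this is
  $3,2,1,2$. So $\Disc$ has weight
  $$
  (30,42,32)-(4,6,0)-(8,10,8)=(18,26,24).
  $$

  The other three edges of $\De$ have lattice length one. Thus for
  $a_0a_1c_{13}c_{22}r\neq0$ the curve avoids the fixed points of the
  toric surface and is smooth along the boundary. Then $\Disc(f)=0$
  means that it is singular in $(\C^*)^2$, which by Bertini's theorem
  is not the case for general $f\in\A$.

  Near a general point of $\{r=0\}$ put $\xi=a_0+a_1x$ and write
  $f=\xi^3+yb(\xi)+y^2\kappa(\xi,y)$. Here $b(0)$ is a unit times $r$,
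  while $b'(0)$ and $\kappa(0,0)$ are nonzero. So there is a
  non--degenerate critical point near $(x_0,0)$. On the
  nine--dimensional space its critical value has nonzero differential,
  and $\Disc$ vanishes where it does. Hence it divides $\Disc$.
  Eliminating $y$ from $f_y=0$ leaves $\xi^3$ plus a unit times
  $b(\xi)^2$, whose critical value is $O(r^3)$. Therefore
  $D:=\Disc/r^3$ is a polynomial on $\A$. Since $r^3$ has weight
  $(4,6,3)$, the weight of $D$ is as claimed.

  For the last statement, $xy$, $x^2y$ and $xy^2$ have independent
  one--jets at each point $(x_1,y_1)\in(\C^*)^2$. So the pairs
  consisting of some $f$ and a singular point form an irreducible
  variety of dimension six. Adding multiples of $xy(x-x_1)(y-y_1)$
  shows that the Hessian is non--degenerate for a general pair.
\end{proof}

We put $\A^\circ=\{a_0a_1c_{13}c_{22}rD\neq0\}\subset\A^s$ and
$X^\circ=\A^\circ/\T$.

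\subsection{Two square integrable forms}\label{2.2}
For $q\in\Q^2$ consider the multivalued form
$$
\om_q=x^{q_1/2}y^{q_2/2}f^{-1/2}\,\frac{dx\wedge dy}{xy}
$$
on $U_f:=(\C^*)^2\setminus\{f=0\}$. We write $\om=\om_p$ and
$\om^*=\om_{p^*}$.

Choose a smooth toric compactification whose fan refines the normal
fan of $\De_f$. The closure of the curve avoids the fixed points. Each
boundary divisor corresponds to a primitive integral affine function
$\ell$ whose minimum on $\De_f$ is zero. If $t=0$ is the divisor and
$\xi$ is a coordinate along it, then up to a unit
\begin{equation}\label{toric}
\om_q=t^{\ell(q)/2-1}g(\xi,t)^{-1/2}\,d\xi\wedge dt,
\end{equation}
where $g(\xi,0)$ is the polynomial given by the face $\{\ell=0\}$.

\begin{lem*}
  Let $f\in\A^s$. Then the form $\om$ for $f$ and the form $\om^*$ for
  $f^\sharp$ are square integrable.
\end{lem*}
\begin{proof}
  We treat both cases together, writing $f$ for the polynomial and $q$
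  for the point, which is interior to $\De_f$.

  First suppose that $f=\phi^2\psi$, with $\phi$ prime to $xy$. Then
  any edge of $\De_f$ of lattice length one comes from the polygon of
  $\psi$. If $a_0\neq0$, there is such an edge from $(0,0)$ to
  $(1,d)$, where $d=\deg_yf\in\{2,3\}$. So $\phi$ depends only on $x$,
  and $\phi^2$ divides the coefficient of $y^d$. This is $c_{13}x$ or
  $x(c_{12}+c_{22}x)$, so $\phi$ is constant. If $a_0=0$, we use
  \eqref{stable}. Either $a_1\neq0$ and there is an edge from $(1,1)$
  to $(3,0)$, or $\De_f$ has width one. So $\phi$ depends only on $y$,
  and $\phi^2$ divides $a_1^3$ or $y(c_{21}+c_{22}y)$, respectively.
  Again $\phi$ is constant.

  The curve in $(\C^*)^2$ is thus reduced of degree at most four. It
  does not consist of four lines through a point of $(\C^*)^2$, since
  the quartic part of $f$ is divisible by $y^2$. Hence it has only
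  simple singularities there. The double cover then has rational
  double points, so $|f|^{-1}$ is locally integrable on $(\C^*)^2$.

  At the boundary we use \eqref{toric}, where $\ell(q)>0$. Near a root
  of $g(\xi,0)$ of multiplicity at most two, the integral of
  $|g|^{-1}$ in $\xi$ is $O(\log 1/|t|)$, because $g$ is reduced. This
  suffices for integrability. The only possible edge of length greater
  than two is the bottom edge of $\De$. If it occurs, we may scale to
  $a_0=a_1=1$ and write
  $$
  f=x^3+3S(y)x^2+S_1(y)x+1=(x+S)^3+A(y)(x+S)+B(y),
  $$
  with $S(0)=1$, $\deg S\leq2$ and $\deg S_1\leq3$. Then $S^3+AS+B=1$
  and $S_1=3S^2+A$. If $A$ and $B$ were both $O(y^4)$, we would get
  $S=1$, $S_1=3$ and $f=(1+x)^3$, which is excluded. Hence
  $|A|^{1/2}+|B|^{1/3}\geq c|y|^{3/2}$ near $y=0$, for some $c>0$.
  Rescaling $x+S$ by this quantity and using $4A^3+27B^2\not\equiv0$,
  we see that the integral of $|f|^{-1}$ in $x$ is
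  $O(|y|^{-3/2}\log1/|y|)$. The remaining factor is $|y|^{q_2-2}$.
  Since $q_2\geq\frac53>\frac32$, the product is integrable.
\end{proof}

\subsection{The variation of Hodge structure}\label{2.3}
For any nonzero polynomial $f$, let $\cL$ be the rank one local system
on $U_f$ such that $\cL$--valued forms are multivalued forms with the
monodromy of $x^{7/12}y^{5/6}f^{-1/2}$. Define
$$
V_f=\operatorname{im}\big(H^2_c(U_f,\cL)\to H^2(U_f,\cL)\big),\qquad
h(u,v)=-\int u\wedge\bar v .
$$
This is an eigenspace in the corresponding image for the cyclic cover
$w^{12}=x^7y^{10}f^{-6}$ of $U_f$. Hence it has a Hodge decomposition
of weight two, in which $H^{2,0}$ consists of the square integrable
holomorphic forms. The Hermitian form $h$ is negative definite on
$H^{2,0}\oplus H^{0,2}$. Since $U_f$ is affine, $h$ is positive
definite on $H^{1,1}$ by the Hodge index theorem.

We shall use the following \textit{specialisation principle}. Let $f$
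vary holomorphically near $f_0$, and choose compactly supported closed
forms which represent a basis of $V_{f_0}$. Their supports lie in
$U_f$ for $f$ near $f_0$. So they define isometric embeddings
$V_{f_0}\to V_f$, which are single valued and parallel in $f$.

\begin{lem*}
  For a general member of each of the following families, $\dim V_f$
  is at least the number in the last column.
  $$
  \renewcommand{\arraystretch}{1.25}
  \begin{array}{l|l|l|c|c}
    \text{family}&\text{vertices of }\De_f&|\ell(p)|\text{ for the edges}
    &\chi(U_f)&\\ \hline
    \A&(0,0),(3,0),(2,2),(1,3)&\frac53,2,\frac76,\frac{11}6&8&6\\
    r=0&(0,0),(3,0),(2,2),(1,3)&\frac53,2,\frac76,\frac{11}6&7&6\\
    c_{22}=0&(0,0),(3,0),(1,3)&\frac53,\frac{13}6,\frac{11}6&7&6\\
    a_1=0&(0,0),(2,1),(2,2),(1,3)&\frac{13}6,\frac56,\frac76,\frac{11}6&6&6\\
    a_0=0&(1,1),(3,0),(2,2),(1,3)&\frac32,2,\frac76,\frac16&5&4\\
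    c_{13}=0&(0,0),(3,0),(2,2),(1,2)&\frac53,2,\frac13,\frac23&6&4\\
    1+xy(c+c'y+y^2)&(0,0),(1,1),(1,3)&\frac12,\frac16,\frac{11}6&2&2\\
    1+xy^2(c+y)&(0,0),(1,2),(1,3)&\frac23,\frac16,\frac{11}6&1&1\\
    xy^2(c+c'x+y)&(1,2),(2,2),(1,3)&\frac13,\frac76,\frac16&1&1
  \end{array}
  $$
  In the first row equality holds.
\end{lem*}
\begin{proof}
  The curve is smooth in $(\C^*)^2$ and transversal to the toric
  boundary, except at the point $(x_0,0)$ when the bottom edge of
  $\De$ occurs. So $\chi(U_f)$ is the area of $\De_f$, reduced by two
  if that edge occurs, and by a further one for the node at $(x_0,0)$
  in the second row.

  Blow up over $(x_0,0)$ until the complement of $U_f$ has normal
  crossings. Call a component of this complement \textit{trivial} if
  $\cL$ has no monodromy around it. The curve itself is not trivial,
  and the monodromy around a toric divisor is $e^{\pi i\ell(p)}$.
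  Since $p\notin\Z^2$, two adjacent toric divisors are never both
  trivial. For $r\neq0$ the point $(x_0,0)$ needs three blow--ups.
  The monodromy exponents of the exceptional curves are
  $\frac13,\frac23,1$, so only the last one is trivial. In the second
  row, one branch of the node is simply tangent to $y=0$. This needs
  two blow--ups, with exponents $-\frac16,\frac16$.

  Let $Y$ be the complement of the nontrivial components. Then $\cL$
  extends to $Y$, we have $H^*_c(Y,\cL)=H^*(Y,\cL)$, and this vanishes
  in degrees zero and four. The set $Y\setminus U_f$ is a disjoint
  union of smooth curves on each of which $\cL$ is nontrivial. So
  $H^2_c(U_f,\cL)\to H^2_c(Y,\cL)$ is surjective and, dually,
  $H^2(Y,\cL)\to H^2(U_f,\cL)$ is injective. Therefore
  $$
  \dim V_f=\dim H^2(Y,\cL)=\chi(Y)+\dim H^1(Y,\cL)+\dim H^3(Y,\cL).
  $$
  A trivial toric divisor which does not belong to an edge adds a copy
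  of $\C^*$ to $U_f$. The divisor of the edge with $\ell(p)=2$ and the
  third exceptional curve each add a sphere with three punctures. It
  follows that $\chi(Y)$ is the number in the last column.

  For equality in the first row, it suffices by duality to show that
  $H^1(Y,\cL^{\pm1})=0$. Project to the $x$--line and restrict to a
  Zariski open set over which $U_f$ is a fibre bundle. The fibres have
  no $H^0$, so $H^1(Y,\cL^{\pm1})$ embeds into the monodromy
  invariants in the first cohomology of a fibre. Substituting $x=t^3$
  and $y=y'/t$ turns $f$ into $a_0^3+c_{13}y'^3+O(t)$, and
  $x^{7/12}y^{5/6}$ into $t^{11/12}y'^{5/6}$. So the cube of the
  monodromy around $x=0$ is a scalar different from one, and there are
  no invariants.
\end{proof}

Over $\A^\circ$ these compactifications form a smooth family. Hence
the spaces $V_f$ form a polarised complex variation of Hodge structure
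$V$, defined over $\Z[\zeta]$ with $\zeta=e^{2\pi i/12}$.

\begin{prop*}
  The Hodge numbers of $V$ are $(1,4,1)$, and the outer summands are
  spanned by $\om$ and $\overline{\om^*}$. The monodromy is contained
  in a cocompact arithmetic lattice $\Lambda\subset U(4,2)$.
\end{prop*}
\begin{proof}
  Let $k\in\{\pm1,\pm5\}$. A square integrable holomorphic form with
  values in $\cL^k$ is a finite linear combination of forms $\om_q$
  with $q\in kp+2\Z^2$. By \eqref{toric}, each $q$ which occurs is
  interior to $\De$. The interior points are
  $$
  k=1:\ p,\qquad k=-1:\ p^*,\ (\tfrac56,\tfrac13),\qquad
  k=5:\ (\tfrac{11}6,\tfrac13),\qquad k=-5:\ \text{none}.
  $$
  Along the third exceptional curve, $x-x_0$, $y$ and $f$ vanish to
  orders $1$, $3$ and $3$. So $\om_q$ has order $\frac32(q_2-1)$
  there, which is $-1$ for $q_2=\frac13$. This excludes the two points
  with $q_2=\frac13$. The forms $\om$ and $\om^*$ are square
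  integrable by Lemma \ref{2.2}, since $f^\sharp$ lies in the
  $\T$--orbit of $f$. With $\dim V_f=6$, this gives the Hodge numbers.

  For $k=\pm5$ we conclude that only $H^{1,1}$ occurs. Thus $h$ has
  signature $(4,2)$ at one place of $\Q(\sqrt3)$ and is definite at
  the other. We take for $\Lambda$ the unitary group of the invariant
  $\Z[\zeta]$--lattice.
\end{proof}

We write the Hodge decomposition as $V=L\oplus W\oplus N$, with
$L=H^{2,0}$, and put $F=L\oplus W$. Then $\om$ is a holomorphic section
of $L$, and $\om^*$ is a holomorphic section of the annihilator
$N^*\subset V^*$ of $F$. Put $m=a_0^{1/4}c_{13}^{1/3}$. The
substitution which defines $f^\sharp$ multiplies
$x^{7/12}y^{5/6}f^{-1/2}$ by $m$. So a choice of branch of $m$ gives a
parallel identification $V_{f^\sharp}\cong V_f$. Under it, the form
$\om^*$ for $f^\sharp$ corresponds to
$$
\om^\sharp:=m\,\om^*.
$$
By a change of variables, the components of $\om$ and $\om^\sharp$ in
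a parallel frame are homogeneous of weights $-\alpha$ and $-\delta$,
respectively. Loops in $\T$ act on $V$ by scalars.

\subsection{Local monodromy}\label{2.4}
For an irreducible component $E$ of $\A\setminus\A^\circ$, put $k_E=4$
if $E=\{a_0=0\}$ and $k_E=6$ if $E=\{c_{13}=0\}$. Put $k_E=1$ if $E$
is given by the vanishing of $a_1$, $c_{22}$ or $r$, and $k_E=2$
otherwise.

Recall Griffiths' theorem \cite[Theorem 9.5]{Griffiths} that a period
map extends holomorphically across a normal crossing divisor around
which the monodromy is trivial.

\begin{prop*}
  (1) The local monodromy group of $V$ at any point $f_0\in\A^s$ is
  finite.

  \noindent
  (2) Let $f_0$ be a general point of $E$. Then the monodromy around
  $E$ has $1$ as an eigenvalue, and its order $k$ divides $k_E$.

  \noindent
  (3) On the local cover of degree $k$ branched along $E$, the
  sections $\om$ and $\om^\sharp$ extend to nowhere vanishing
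  holomorphic sections of $L$ and $N^*$.
\end{prop*}
\begin{proof}
  (1) Applying the specialisation principle to $f$ and to $f^\sharp$,
  we obtain subspaces $V'\cong V_{f_0}$ and $V''\cong V_{f_0^\sharp}$
  of the nearby fibres. The local monodromy acts trivially on $V'$,
  and on $V''$ it acts by the character determined by $m$. By Lemma
  \ref{2.2}, both subspaces contain negative vectors.

  If $a_0c_{13}$ vanishes at $f_0$, the character is nontrivial, so
  $V'\perp V''$. Otherwise $f_0^\sharp$ lies in the orbit of $f_0$.
  Then both $\om$ and $\om^*$ are square integrable for $f_0$, and
  each of $V'$ and $V''$ contains a negative plane. In both cases the
  local monodromy preserves a negative plane. It therefore lies in a
  compact subgroup of $U(4,2)$, and it is discrete by Proposition
  \ref{2.3}.

  (2) The eigenvalue $1$ occurs on $V'$. If $k_E=1$, then $\dim V'=6$
  by Lemma \ref{2.3}. For $a_0=0$, the fifth and seventh rows of that
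  lemma give $\dim V'\geq4$ and $\dim V''\geq2$, so $k=4$. For
  $c_{13}=0$, the sixth and eighth rows give $\dim V'\geq4$ and an
  eigenvalue of order three. The family $c_{13}^2f(x,y/c_{13})$
  specialises to the ninth row, and this substitution produces the
  factor $c_{13}^{1/6}$. So there is also an eigenvalue of order six.
  The eigenspaces found fill out $V$, and $k=6$.

  In the remaining case the curve acquires nodes in $(\C^*)^2$ by
  Lemma \ref{2.1}, and nothing changes at the boundary. The cyclic
  cover has ramification index two along the curve, so it acquires
  ordinary double points. By the Picard--Lefschetz formula the
  monodromy is a product of commuting reflections of order two.

  (3) The Hodge decomposition extends by Griffiths' theorem. Its value
  $L_0\oplus W_0\oplus N_0$ over $f_0$ is invariant under the
  monodromy. In homogeneous coordinates, $-h(\om,\om)$ is a constant
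  multiple of the integral of $|x^5y^2z^5f^6|^{-1/6}$ over $\PP^2$.
  This is finite at $f_0$. By \cite[Theorem 0.2]{DK}, if a negative
  power of the modulus of a holomorphic function is locally
  integrable, then it varies continuously in $L^1_{\rm loc}$ when the
  function is perturbed. So $h(\om,\om)$ is bounded, and $\om$ extends
  holomorphically. Its inner products with vectors of $V'$ converge to
  those of the nonzero class $\om\in V_{f_0}$. Hence $\om$ does not
  vanish over $f_0$, and $L_0$ is not orthogonal to $V'$.

  In the same way, the restriction of $\om^\sharp$ to $V''$ extends
  holomorphically and is nonzero over $f_0$. It thus suffices to show
  that $N_0$ is not orthogonal to $V''$. This is clear if $V''$
  contains a negative plane. Otherwise $a_0c_{13}=0$ at $f_0$. The
  invariant line $L_0$ has eigenvalue $1$, since it is not orthogonal
  to $V'$. Therefore $L_0\perp V''$. If also $N_0\perp V''$, then
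  $V''\subset W_0$ would be positive definite, a contradiction.
\end{proof}

\subsection{The uniformisation theorem}\label{2.5}
Scalars in $\Lambda$ and determinants of elements of $\Lambda$ are
twelfth roots of unity. Choose a torsion free normal subgroup
$\Lambda_0\subset\Lambda$ of finite index which lies in $SU(4,2)$. It
embeds into $PU(4,2)$. The projective monodromy of $V$ factors through
$\pi_1(X^\circ)$, and the preimage of $\Lambda_0$ defines a finite
cover $M^\circ\to X^\circ$. On $M^\circ$ we obtain a variation of
Hodge structure with monodromy in $\Lambda_0$ and the same period map,
which we again denote by $V=L\oplus W\oplus N$. Let $M$ be the
normalisation of $X$ in $M^\circ$. This is a normal projective variety
which is finite over $X$. We write $\alpha$ and $\delta$ also for the
pullbacks of these classes to $M$.

\begin{lem*}
  The local system $V$ and its period map extend to $M$, and we have
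  $c_1(L)=\alpha$ and $c_1(N)=-\delta$ in rational cohomology.
\end{lem*}
\begin{proof}
  Locally, $X$ is the quotient of a slice in $\A^s$ by a finite group.
  So by part (1) of Proposition \ref{2.4} the projective local
  monodromy groups on $X$ are finite. Since $\Lambda_0$ is torsion
  free, those on $M$ are trivial, and $V$ extends. The period map
  extends to a resolution of $M$ by Griffiths' theorem. A horizontal
  holomorphic map from a compact connected variety to a period domain
  is constant \cite[Section 8]{GS}. So the extension is constant on
  the fibres of the resolution, and it descends to $M$ by normality.

  By part (2) of that proposition, the ramification index of $M\to X$
  over the image of $E$ is exactly $k$. By part (3), outside a subset
  of codimension two, $\om^{12}$ and $(\om^\sharp)^{12}$ identify
  $L^{12}$ and $N^{-12}$ with the bundles defined by the weights
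  $12\alpha$ and $12\delta$. Since $M$ is normal, suitable powers of
  these isomorphisms extend to $M$.
\end{proof}

Let $\rho:\pi_1(M)\to\Lambda_0$ be the monodromy, and let $P:\tilde
M\to\PP^5$ be the equivariant map on the universal cover which is
given by $L$.

\begin{thm*}
  The variety $M$ is smooth, and $P$ is an immersion. The line bundle
  $L\otimes N$ is ample, and $c_1(N)^4\neq0$.
\end{thm*}
\begin{proof}
  By the Lemma, \eqref{ample} and \eqref{big}, the last sentence holds
  and $L$ is ample.

  We first show that the fibres of $P$ are discrete. The points which
  are not isolated in their fibre define a closed analytic subset of
  $M$. On an irreducible component of this subset, $P$ is nowhere an
  immersion. The curvature form of $L$ is a pullback under $P$, so $L$
  has degree zero on the component. This contradicts ampleness.

  Next we show that $P$ is an immersion in codimension one. Let
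  $\Omega$ be the four--form on $\A$ obtained by inserting the three
  generators of $\T$ into the standard volume form. Its weight is the
  sum $(\frac{17}3,8,9)$ of the weights of the coordinates. On
  $\A^\circ$, the $\bigwedge^5V$--valued four--form
  $\om\wedge(\nabla\om)^4$ is annihilated by these generators, since
  $\om$ is homogeneous. By Griffiths transversality it has values in
  $\bigwedge^5F$, which a parallel volume element identifies with
  $N^*$. Hence
  $$
  \om\wedge(\nabla\om)^4=J\,\Omega\otimes\om^\sharp
  $$
  for a holomorphic function $J$ on $\A^\circ$, which is defined up to
  twelfth roots of unity. It vanishes exactly where $P$ fails to be an
  immersion, so $J\not\equiv0$. Its weight is
  $$
  -5\alpha+\delta-(\tfrac{17}3,8,9)=-(\tfrac{97}{12},\tfrac{65}6,13).
  $$
  On the other hand, Lemma \ref{2.1} shows that
  $a_0^{3/4}c_{13}^{5/6}D^{1/2}$ has weight
  $$
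  \tfrac34(\tfrac13,0,0)+\tfrac56(1,1,3)+\tfrac12(14,20,21)
  =(\tfrac{97}{12},\tfrac{65}6,13).
  $$
  So $\tilde J:=Ja_0^{3/4}c_{13}^{5/6}D^{1/2}$ has weight zero.

  Near a general point of a component $E$, let $t$ be a $k$th root of
  a local equation of $E$. On the branched cover, $\Omega$ is
  $t^{k-1}$ times a nowhere vanishing form. So $Jt^{k-1}$ is
  holomorphic by part (3) of Proposition \ref{2.4}. Since $k$ divides
  $k_E$, the function $\tilde J$ is the product of $Jt^{k-1}$ with a
  bounded function. Thus $\tilde J^{12}$ extends holomorphically
  outside a subset of codimension two, and hence to all of $\A$.
  Having weight zero, it is a nonzero constant. Therefore $J$ has no
  zero on $\A^\circ$, and $Jt^{k-1}$ is nonzero at the general point
  of each $E$. This says that outside an analytic subset of
  codimension two, $M$ is smooth and $P$ is an immersion.

  Finally, take any point of $\tilde M$, with Hodge decomposition
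  $L_0\oplus W_0\oplus N_0$. Nearby, let $P_0$ be the composition of
  $P$ with the projection from $N_0$ to $\PP^4$. Along any holomorphic
  curve, $P$ is tangent to the hyperplane $\PP(F)$, as one sees on a
  resolution. Near our point this hyperplane does not contain $N_0$.
  So $P_0$ also has discrete fibres and is an immersion outside a
  subset of codimension two. It thus presents a neighbourhood of the
  point as a finite normal cover of a ball, unramified outside a
  subset of codimension two. The complement of such a subset is simply
  connected, so the cover has degree one and $P_0$ is a local
  isomorphism.
\end{proof}

\section{From hypersurfaces to compact quotients}\label{3}

\subsection{The second fundamental form}\label{3.1}
We now work in a more general setting. Let $M$ be a compact connected
complex manifold of dimension $2n$. Let $V=L\oplus W\oplus N$ be a
polarised complex variation of Hodge structure on $M$ with Hodge
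numbers $(1,2n,1)$ and monodromy $\rho:\pi_1(M)\to SU(2n,2)$. We assume
that the map $P:\tilde M\to\PP^{2n+1}$ given by $L$ is an immersion.

The Higgs field then identifies the holomorphic tangent bundle $TM$
with $L^*\otimes W$. We use the metric $h$ on $W$ and $-h$ on $L$ and
$N$. These induce a K\"ahler metric $g$ on $M$. The square of the
Higgs field is the second fundamental form $\II$ of $P$, a holomorphic
section of $S^2T^*M\otimes L^*\otimes N$. Flatness of $V$ shows that
$L$ and $N$ have curvatures $|\xi|^2$ and $-|\II(\xi,\cdot)|^2$ in the
direction $\xi$, and that the curvature of $g$ is
\begin{equation}\label{gauss}
R(\xi_1,\bar\xi_2,\xi_3,\bar\xi_4)=
\langle\II(\xi_1,\xi_3),\II(\xi_2,\xi_4)\rangle
-g(\xi_1,\xi_2)g(\xi_3,\xi_4)-g(\xi_1,\xi_4)g(\xi_3,\xi_2).
\end{equation}
Let $\sigma$ be the maximum of $|\II(\xi,\xi)|$ over all unit vectors.
Since $\II$ is symmetric, we have
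$|\II(\xi,\eta)|\leq\sigma|\xi||\eta|$. The weak inequality
$\sigma\leq1$ below is an estimate of the type known for maximal
spacelike submanifolds, compare \cite{Ishihara}. We need it to be
strict.

\begin{prop*}
  If $L\otimes N$ is ample, then $\sigma<1$, and $g$ has negative
  sectional curvature.
\end{prop*}
\begin{proof}
  We may assume that $\sigma>0$. On the unit sphere bundle of $TM$ let
  $Z$ be the complex vector field whose value at $\xi$ is the
  horizontal lift of $\xi$. Put $X_1=Z+\bar Z$ and $X_2=i(Z-\bar Z)$.
  Since $\II$ is holomorphic, the curvature formulae give
  $$
  (\nabla_{\bar\xi}\nabla_\xi\II)(\xi,\xi)=
  \big((|\II(\xi,\cdot)|^2+1)+2(|\II(\xi,\cdot)|^2-2)\big)\II(\xi,\xi)
  $$
  for $|\xi|=1$. So wherever $u=\log|\II(\xi,\xi)|^2$ is finite, it
  satisfies
  $$
  (X_1^2+X_2^2)u=12(|\II(\xi,\cdot)|^2-1)\geq12(e^u-1)\geq12u.
  $$
  At a maximum of $u$ we obtain $\sigma\leq1$.

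  Suppose that $\sigma=1$. By Bony's maximum principle \cite[Section
  3]{Bony}, a non--negative maximum of a subsolution of
  $X_1^2+X_2^2-12$ propagates along the integral curves of $X_1$ and
  $X_2$. So the non--empty compact set $\Sigma=\{u=0\}$ is invariant
  under both flows. By ampleness there is a smooth real function
  $\phi$ on $M$ such that
  $$
  1-|\II(\xi,\cdot)|^2+\partial\bar\partial\phi(\xi,\bar\xi)>0
  $$
  for all unit vectors $\xi$. On $\Sigma$ we have
  $|\II(\xi,\cdot)|=1$, and hence $(X_1^2+X_2^2)\phi>0$. This is
  impossible at a maximum of $\phi$ on $\Sigma$.

  For the last claim, let $\xi$ and $\eta$ be unit vectors with
  $g(\xi,\eta)=it$, $t\in\mathbb R$. By \eqref{gauss}, the curvature
  of the corresponding real plane is a positive multiple of
  $$
  |\II(\xi,\eta)|^2-\operatorname{Re}\langle\II(\xi,\xi),
  \II(\eta,\eta)\rangle-1-3t^2.
  $$
  The first two terms add up to at most
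  $\frac18\sum_\pm|\II(\xi\pm i\eta,\xi\pm i\eta)|^2\leq
  \sigma^2(1+t^2)$.
\end{proof}

\subsection{The behaviour at infinity}\label{3.2}
On $\tilde M$ we view vectors of $\C^{2n,2}$ as parallel sections of
$V$. The first part of the next lemma adapts the description of
spacelike submanifolds of pseudo--hyperbolic space as Lipschitz
graphs, see for example \cite{CTT}.

\begin{lem*}
  (1) Let $x,y\in\tilde M$, let $e\in L_x$ and $e'\in L_y$ be unit
  vectors, and let $u$ be the component of $e$ in $W_y$. Then
  $\operatorname{dist}(x,y)\leq|u|$ and $|h(e,e')|\geq1$.

  \noindent
  (2) Suppose that $\sigma<1$. Let $z_1$ and $z_2$ lie in a totally
  isotropic subspace of $\C^{2n,2}$, and suppose that their components
  in $L$ vanish nowhere on $\tilde M$. Then $z_1$ and $z_2$ are
  proportional.
\end{lem*}
\begin{proof}
  (1) Let $S$ be the unit circle bundle of $L$ over $\tilde M$, and
  let $\pi:S\to W_y$ be the orthogonal projection. A horizontal curve
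  in $S$ has its velocity in $W$, and its length is that of the curve
  in $\tilde M$ below it. The projection $W_x\to W_y$ is an
  isomorphism which does not decrease lengths. So $\pi$ is a
  submersion and, by completeness, paths in $W_y$ have unique
  horizontal lifts, which are not longer.

  Lifting radial segments retracts $S$ onto $\pi^{-1}(0)$. This set is
  therefore a connected one--dimensional submanifold, and it is
  invariant under the circle action. So it is the fibre of $S$ over
  $y$. Thus there is a horizontal curve $tu+v(t)$, $0\leq t\leq1$,
  with $v(t)\in L_y\oplus N_y$, which starts in $L_y$ and ends at $e$.
  This gives the first inequality.

  We have $|v|^2=1+t^2|u|^2$ and $|v'|\leq|u|$. Hence $v/|v|$ has
  speed at most $|u|/(1+t^2|u|^2)$, and the angle between $v(0)$ and
  $v(1)$ is at most $\arctan|u|$. Consequently
  $|h(e,e')|\geq|v(1)|\cos\arctan|u|=1$.

  (2) Let $z$ be a null vector whose component in $L$ vanishes
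  nowhere. Along a curve with unit tangent $\xi$, choose unit sections
  $e$ of $L$ and $\nu$ of $N$ which are parallel for the Chern
  connections. Use $e$ to identify $W$ with $TM$, and write
  $z=a(e+v+w\nu)$. The vector field $v$ and the function $|w|$ do not
  depend on these choices, and $|v|^2=1+|w|^2$. Since $z$ is parallel,
  we have $a'=-a\,g(v,\xi)$ and $(aw)'=-a\,\II(\xi,v)$, so
  \begin{equation}\label{ode}
  w'=w\,g(v,\xi)-\II(\xi,v).
  \end{equation}
  The integral curves of the unit field $v/|v|$ exist for all times.
  Along them $|w|'\geq|w|(|w|-\sigma)$ as long as $|w|>\sigma$, which
  would force $|w|$ to blow up in finite time. Hence $|w|\leq\sigma$
  everywhere.

  Now suppose that $z_1$ and $z_2$ span a totally isotropic plane. At
  each point this plane is the graph of an isometry $L\oplus N\to W$.
  So $v_j=\xi_1+w_j\xi_2$ with $\xi_1,\xi_2$ orthonormal, and $w_1\neq
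  w_2$. Here $\xi_1$ is a well defined unit vector field on $\tilde
  M$. Along its integral curves, \eqref{ode} gives
  $$
  (w_1-w_2)'=(1-\II(\xi_1,\xi_2))(w_1-w_2).
  $$
  Since $\sigma<1$, the function $|w_1-w_2|$ grows exponentially. This
  contradicts $|w_j|\leq\sigma$.
\end{proof}

By a \textit{limit} of an unbounded subset of $SU(2n,2)$ we mean a
limit of matrices $\gamma_j/\|\gamma_j\|$, where the $\gamma_j$ lie in
the subset and $\|\gamma_j\|\to\infty$.

\begin{prop*}
  In the setting of \ref{3.1}, suppose that $L\otimes N$ is ample and
  $c_1(N)\neq0$ in rational cohomology. Then $\rho$ is injective, its
  image $\Ga$ is discrete, and all limits of $\Ga$ have rank one. The
  action of $\Ga$ on $SU(2n,2)/Sp(n,1)$ is free, proper and cocompact.
\end{prop*}
\begin{proof}
  By Proposition \ref{3.1}, $M$ is aspherical. So $\pi_1(M)$ is
  torsion free and has cohomological dimension $4n$. The first
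  inequality of the Lemma shows that $\rho$ is a proper map. Hence it
  is injective with discrete image.

  The lines $L_x$ span $\C^{2n,2}$. Otherwise the tangent hyperplane
  $L\oplus W$ would be constant, and $N$ would be flat. Let $Q$ be a
  limit of $\Ga$, so that the image of $Q$ is totally isotropic. Take
  $y\in\tilde M$ and $e\in L_y$ with $Qe\neq0$. By the second
  inequality of the Lemma, the holomorphic sections
  $h(\,\cdot\,,\gamma_je)$ of $L^*$ vanish nowhere. By Hurwitz's
  theorem, $h(\,\cdot\,,Qe)$ vanishes nowhere or identically, and the
  latter is impossible because the lines $L_x$ span. By part (2) of
  the Lemma all these vectors $Qe$ are proportional. So $Q$ has rank
  one.

  The group $Sp(n,1)$ commutes with a quaternionic structure, so its
  limits have even rank. If the action were not proper, infinitely
  many elements of $\Ga$ would lie in $C\,Sp(n,1)\,C$ for some compact
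  set $C$. Then $\Ga$ would have a limit of even rank. So the action
  is proper, and it is free since $\Ga$ is torsion free.

  By \cite[Corollary 5.5]{Kobayashi}, see also \cite{KT}, a proper
  action of a finitely generated torsion free discrete subgroup on a
  reductive space $G/H$ is cocompact if and only if its cohomological
  dimension is the difference of the dimensions of the Riemannian
  symmetric spaces of $G$ and $H$. Here this difference is $8n-4n=4n$.
\end{proof}

\subsection{The exotic quotient}\label{3.3}
We can now combine the two sections.

\begin{thm*}
  There is a Zariski dense discrete subgroup $\Ga\subset SU(4,2)$
  which acts freely, properly and cocompactly on $SU(4,2)/Sp(2,1)$. In
  particular, this space has a non--standard compact quotient. The
  group $\Ga$ is contained in a cocompact arithmetic lattice, and it
  is the fundamental group of a projective fourfold $M$ with a
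  K\"ahler metric of negative sectional curvature.
\end{thm*}
\begin{proof}
  By Theorem \ref{2.5}, Propositions \ref{3.1} and \ref{3.2} apply to
  the fourfold $M$ constructed there. It remains to prove Zariski
  density. This implies that the quotient is non--standard, since
  $SU(4,2)$ itself does not act properly.

  Let $S$ be the identity component of the real Zariski closure of
  $\Ga$. Passing to a finite cover of $M$, we may assume that
  $\Ga\subset S$. A polarised complex variation of Hodge structure on
  a projective manifold is a direct sum of subvariations with
  irreducible monodromy \cite[1.11--1.13]{Deligne}. The line bundle
  $L$ lies in one summand, and the lines $L_x$ span $\C^6$. So $S$
  acts irreducibly and is semisimple. Its complexified Lie algebra is
  therefore one of
  $$
  \mathfrak{sl}_2,\quad \mathfrak{sl}_3,\quad
  \mathfrak{sl}_2\oplus\mathfrak{sl}_2,\quad
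  \mathfrak{sl}_2\oplus\mathfrak{sl}_3,\quad
  \mathfrak{so}_6,\quad \mathfrak{sp}_6,\quad \mathfrak{sl}_6.
  $$
  In the first four cases the symmetric space of $S$ has dimension at
  most seven, whereas $\Ga$ has cohomological dimension eight.

  In the next two cases $S$ preserves a bilinear form as well as $h$.
  So it commutes with a real or quaternionic structure, which is
  compatible with $h$ because the signature is not split. Then $S$ is
  $SO_0(4,2)$ or $Sp(2,1)$. Both have symmetric spaces of dimension
  eight, so $\Ga$ is cocompact in $S$. Both groups have limits of rank
  two, and hence so does $\Ga$. This contradicts Proposition
  \ref{3.2}, so $S=SU(4,2)$.
\end{proof}

\begin{cor*}
  No subgroup of finite index in $\Ga$ is isomorphic to a cocompact
  lattice in a real reductive Lie group. Hence no finite cover of
  $\Ga\backslash SU(4,2)/Sp(2,1)$ is a deformation of a standard
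  quotient.
\end{cor*}
\begin{proof}
  Otherwise a finite cover $M'$ of $M$ would be homotopy equivalent to
  a closed locally symmetric space of non--positive curvature. This
  space has dimension eight, and it has rank one because $\Ga$ is word
  hyperbolic. A map from a compact K\"ahler manifold to a closed
  non--Hermitian locally symmetric space of non--compact type is not
  surjective in homology \cite{CT}. So the space is a ball quotient.
  By Siu's rigidity theorem \cite{Siu}, $M'$ is then itself a ball
  quotient, and therefore $10\ch_2(TM')=c_1(TM')^2$.

  However, $TM=L^*\otimes W$ and flatness of $V$ give
  $\ch(TM)=6e^{-\alpha}-1-e^{-\alpha-\delta}$. Thus
  $$
  10\ch_2(TM)-c_1(TM)^2=30\alpha^2-5(\alpha+\delta)^2-(5\alpha-\delta)^2
  =-6\delta^2.
  $$
  By \eqref{big}, this class is nonzero on every finite cover of $M$.
\end{proof}

\subsection*{Remarks}
(1) By \cite[Theorem 1.11]{KT}, $\Ga$ is Anosov with respect to the
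stabiliser of a null line. It has infinite index in the lattice
$\Lambda_0$, whose cohomological dimension is sixteen.

\noindent
(2) Ampleness of $L\otimes N$ cannot be dropped from Proposition
\ref{3.2}. A torsion free cocompact lattice in $SO_0(2n,2)$ satisfies
all the other hypotheses, with $P(\tilde M)$ contained in a quadric.
In that case $L\otimes N$ is trivial, $\sigma=1$, and the action is
not proper.

\noindent
(3) The criterion of Proposition \ref{3.2} holds for all $n$, but the
construction in Section \ref{2} is specific to $n=2$. We do not know
whether $SU(2n,2)/Sp(n,1)$ has non--standard compact quotients for
$n\geq3$.

\end{document}
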